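# Cohomology vanishing for ad-nilpotent ideals beyond type A

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $I$ be an ad-nilpotent ideal of a Borel subalgebra. We prove that $H^i(G/B,S^jI^*)=0$ for $i>0$ in every Lie type, as predicted by Fenn and Sommers. For symplectic and orthogonal groups we prove that the vanishing persists after twisting by any dominant weight off one explicit face of the Weyl chamber. In particular, Broer's vanishing conjecture holds for all classical groups and all regular dominant weights.

## 1. Introduction

Let $G$ be a simply connected complex semisimple group with Borel subgroup $B$, and let $\mathfrak n$ be the nilradical of $\mathfrak b$. An *ideal* is a $B$-stable subspace $I\subset\mathfrak n$. Write $\Delta_I$ for its set of roots. Put $Y_I=G\times^BI$, and let $\mathcal L_\lambda$ be the pullback to $Y_I$ of $G\times^B\mathbb C_{-\lambda}$. For dominant $\lambda$, consider the statement

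$$H^i(Y_I,\mathcal L_\lambda)=\bigoplus_{j\ge0}H^i(G/B,S^jI^*\otimes\mathbb C_{-\lambda})=0\quad\text{for all }i>0.\tag{V}$$

When $I$ is the nilradical $\mathfrak u_P$ of a parabolic subalgebra, (V) is Broer's conjecture. For arbitrary ideals in type A, it is the Chen–Haiman conjecture. See [BMP, Ka] for the history.

### Previous results

* Broer proved (V) for $I=\mathfrak n$ [B1], and for $I=\mathfrak u_P$ when $\lambda$ is a character of $P$ [B2].
* In type A, Hague proved (V) for $I=\mathfrak u_P$ and regular $\lambda$ [Ha]. Kato proved it for all $I$ and $\lambda$ [Ka]; see also Grantcharov [Gr].
* In other types there are partial results of Hague [Ha] and Panyushev [P2]. For a general ideal, the Grauert–Riemenschneider method requires $\lambda+\sum_{\alpha>0,\,\alpha\notin\Delta_I}\alpha$ to be dominant. Already for the Siegel parabolic of $Sp_{2n}$, this forces $\lambda_n\ge n-1$.
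* For $\lambda=0$, (V) is known for Jacobson–Morozov ideals [Hi, P1]. Fenn and Sommers proved it for all ideals in type A. They predicted it in all types, and report that it has been checked for most ideals in the exceptional groups [FS, §5.1].

### New results

**Theorem A.** *Let $G$ be of any type and let $I$ be any ideal. Then*
$$H^i(G/B,S^jI^*)=0\qquad(i>0,\ j\ge0).$$
*More generally, (V) holds for every dominant $\lambda$ orthogonal to the simple roots that are not in $\Delta_I$.*

This settles the problem of Fenn and Sommers.

For classical groups, write $\lambda=\sum_{i=1}^n\lambda_i\varepsilon_i$ in the standard coordinates. Let $I\neq0$.

* In type $C_n$, let $k(I)$ be the largest $i$ with $2\varepsilon_i\in\Delta_I$.
* In types $B_n$ and $D_n$, let $m(I)$ be the largest $i$ such that $\Delta_I$ is not invariant under $\varepsilon_i\mapsto-\varepsilon_i$.
* In type $D_n$ with $m(I)=n$, apply the diagram automorphism if necessary, so that $\Delta_I$ contains more roots $\varepsilon_i+\varepsilon_n$ than roots $\varepsilon_i-\varepsilon_n$.

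**Theorem B.** *Let $\lambda$ be dominant and $n\ge2$. Then (V) holds under the following conditions.*

| Type | Condition |
|---|---|
| $C_n$ with $k(I)=n$ | none |
| $C_n$ with $k(I)<n$ | $\lambda_{k(I)}>\lambda_{k(I)+1}$ |
| $B_n$, or $D_n$ with $m(I)<n$ | $\lambda_{m(I)}>0$ |
| $D_n$ with $m(I)=n$ | $\lambda_{n-1}+\lambda_n>0$ |

**Corollary.** *Statement (V), and hence Broer's conjecture, holds in each of these cases:*

1. *$G$ is classical, $I$ is arbitrary, and $\lambda$ is regular dominant.*
2. *$G=Spin_{2n+1}$, $I$ is arbitrary, and $\lambda$ is any dominant spin weight.*
3. *$G=Sp_{2n}$, $\Delta_I$ contains the long simple root, and $\lambda$ is any dominant weight. This includes $I=\mathfrak u_P$ whenever the Levi factor of $P$ is a product of general linear groups.*

Define $p_I(\gamma;q)$ by $\sum_\gamma p_I(\gamma;q)e^\gamma=\prod_{\alpha\in\Delta_I}(1-qe^\alpha)^{-1}$. By Borel–Weil–Bott, (V) implies that
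$$\sum_{w\in W}\operatorname{sgn}(w)\,p_I\big(w(\xi+\rho_G)-\lambda-\rho_G;q\big)\in\mathbb N[q]$$
for every dominant $\xi$. In the above range this proves the conjectured positivity of the parabolic $q$-analogues studied by Lecouvey [Le]. It also removes the vanishing hypothesis, in that range, from Hague's theorem on Brylinski–Kostant filtrations of even nilpotent elements [Ha].

I do not prove Broer's conjecture in full. On the excluded face, and in exceptional types, only the weights of Theorem A are covered.

### Method

One ingredient is the idea in Yu's paper [Yu] of studying an ideal through an affine hyperplane in the root space and the grading it defines. Yu places the minimal roots of $I$ on such a hyperplane. We need the following separating form, due to Shi [Sh].

**Hyperplane theorem.** *For every ideal $I$ there is a dominant $x\in\mathfrak t_{\mathbb R}$ with*
$$\alpha(x)>1\ \text{ for }\alpha\in\Delta_I,\qquad \alpha(x)<1\ \text{ for all other roots }\alpha.\tag{1}$$

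The solutions of (1) form an open convex set.

For Theorem A, we translate this hyperplane to compare fibres of $Y_I\to\mathfrak g$ with Springer fibres. For Theorem B, we read $x$ as a rule for building a chain of lattices in an affine Bott–Samelson variety. The use of such varieties comes from Kato's type A proof [Ka], whose lattice form [Gr] goes back to Lusztig. The new ingredients are a bundle of Hermitian forms over this variety (§4) and a vanishing lemma that allows boundary coefficients greater than one (§5).

We use the relative Kawamata–Viehweg theorem: if $S$ is smooth and projective over an affine variety, $(S,\Theta)$ is klt, and $M$ is a line bundle with $M-K_S-\Theta$ relatively nef and big, then $H^{>0}(S,M)=0$. Line bundles are written additively, and $\equiv$ means equality of degrees on all complete curves.

## 2. Proof of Theorem A

The image of the projective map $\pi:Y_I\to\mathfrak g$ is the closure of a nilpotent orbit $\mathbb O$. Fix $e\in\mathbb O$. By generic smoothness and equivariance, $F=\pi^{-1}(e)\subset G/B$ is smooth.

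**Step 1: $H^{>0}(F,\mathcal O_F)=0$.** This can also be extracted from [PS, §3]. The hyperplane gives a short reduction to Springer fibres.

Complete $e$ to an $\mathfrak{sl}_2$-triple with semisimple element $h$. After conjugation, $h\in\mathfrak t$. Let $\mathfrak g=\bigoplus\mathfrak g_i$ be the resulting grading, and let $G_0$ be the centralizer of $h$. The cocharacter $h$ acts on $F$ and on the Springer fibre $\mathcal B_e$.

The fixed components of $G/B$ are the varieties $G_0wB/B\cong G_0/B_0$, where $B_0=G_0\cap wBw^{-1}$. The intersection of $F$ with such a component is
$$\{gB_0: g^{-1}e\in wI\cap\mathfrak g_2\}.$$
Choose $x$ generic in (1), so that $y=wx-h/2$ is regular. Let $B_y$ be the Borel subgroup defined by $y$, with nilradical $\mathfrak n_y$. If $\alpha(h)=0$ then $\alpha(y)=\alpha(wx)$. If $\alpha(h)=2$ then $\alpha(y)=\alpha(wx)-1$. Hence
$$G_0\cap B_y=B_0,\qquad \mathfrak n_y\cap\mathfrak g_2=wI\cap\mathfrak g_2.$$

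Thus each component of $F^h$ is isomorphic to a component of $\mathcal B_e^h$. The cohomology of these smooth projective varieties is spanned by algebraic cycles [DLP, §3], so they have no holomorphic forms of positive degree. By Białynicki-Birula, each component of $F$ is birational to the product of a fixed component with a projective space. Birational invariance of holomorphic forms and Hodge symmetry give the claim.

**Step 2: the case $\lambda=0$.** Let $f:Y_I\to\overline Y=\operatorname{Spec}\mathbb C[Y_I]$ be the Stein factorization of $\pi$. The normal variety $\overline Y$ is finite over $\overline{\mathbb O}$. It contains a finite homogeneous cover $\widetilde{\mathbb O}$ of $\mathbb O$, whose complement has codimension at least two. Therefore $\overline Y=\operatorname{Spec}\mathbb C[\widetilde{\mathbb O}]$.

Such a variety has rational Gorenstein singularities ([B3, §6], extending [Hi, P1]). Its canonical sheaf is generated by the top power of the invariant symplectic form.

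Kollár's theorem [Ko, Theorem 7.1] says that $Rf'_*\mathcal O=\mathcal O$ for a surjection $f'$ of smooth projective varieties whose general fibre is connected and has $H^{>0}(\mathcal O)=0$. By Step 1, this applies to a smooth projective birational model of $f$. Since $Y_I$ and $\overline Y$ both have rational singularities, we obtain
$$Rf_*\mathcal O_{Y_I}=\mathcal O_{\overline Y}.\tag{2}$$
As $\overline Y$ is affine, (V) follows for $\lambda=0$.

**Step 3: twisting.** Let $Q=LU_Q$ be the standard parabolic whose Levi factor has as simple roots those not in $\Delta_I$. Then $I=I_L\oplus\mathfrak u_Q$ for an ideal $I_L$ of $L$, and $\lambda$ is a dominant character of $Q$. Let $\overline Y_L$ be the variety of Step 2 for $I_L$, and put
$$M=G\times^Q(\overline Y_L\times_{\mathfrak l}\mathfrak q).$$

Locally over $G/Q$, the natural map $Y_I\to M$ is the product of $Y_{I_L}\to\overline Y_L$ with a smooth variety. So $M$ has rational singularities, and (2) gives $H^i(Y_I,\mathcal L_\lambda)=H^i(M,\mathcal L_\lambda)$.

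The canonical sheaf of $M$ is trivial: $\overline Y_L$ has an invariant volume form, and the contributions of $G/Q$ and $\mathfrak u_Q$ cancel. The projective map $M\to\mathfrak g$ is generically finite onto its image, because the orbit induced from $\mathbb O_L$ has dimension $\dim\mathbb O_L+2\dim\mathfrak u_Q=\dim M$ [LS].

Hence $\mathcal L_\lambda$ is relatively nef and big on a resolution $\widetilde M$ of $M$. By Kawamata–Viehweg,
$$H^i(M,\mathcal L_\lambda)=H^i(\widetilde M,K_{\widetilde M}+\mathcal L_\lambda)=0\qquad(i>0).\qquad\blacksquare$$

## 3. From the hyperplane to a lattice model

The rest of the paper proves Theorem B.

### 3.1. Normalization

Let $V=\mathbb C^N$ be the defining representation, with form $\langle u,v\rangle=\tau\langle v,u\rangle$, where $\tau=\pm1$. Define an integer $m\le n$ as follows.

In the symplectic case put $m=n$. In the orthogonal case, if $m(I)<n$ and $\lambda_n=0$, let $m$ be the last index with $\lambda_m\ne0$. Otherwise put $m=n$. In type D with $m(I)<n$, the diagram automorphism fixes $I$, so we may assume $\lambda_n\ge0$.

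In the orthogonal case we then have $m\ge m(I)$, and the hypothesis of Theorem B gives
$$\lambda_i=0\ \ (i>m),\qquad \lambda-\tfrac12(\varepsilon_1+\dots+\varepsilon_m)\ \text{ is dominant.}\tag{3O}$$

Choose $x$ as in (1). In the orthogonal case, average it over the sign changes preserving $\Delta_I$, so that $x_i=0$ for $m(I)<i\le n$. By our normalization in type D, the eigenvalues of $x$ on $V$ satisfy
$$x_1\ge\dots\ge x_N,\qquad x_{N+1-i}=-x_i.$$
After a slight rescaling, no difference $x_i-x_j$ equals $1$. Put
$$k=\#\{i:x_i>\tfrac12\},\qquad \varphi(j)=\#\{i:x_i>x_j+1\}.$$
Then $1\le k\le m$, the function $\varphi$ is nondecreasing, $\varphi(j)<j$, and $\varphi(N-k)\le k$.

In the symplectic case $k=k(I)$, and the hypothesis gives
$$\lambda+\varepsilon_{k+1}+\dots+\varepsilon_n\ \text{ is dominant.}\tag{3S}$$

Let $V_\bullet$ be the standard flag. By (1), an element $X\in\mathfrak g$ lies in $I$ exactly when $X_{ij}=0$ for all $i,j$ with $x_i-x_j<1$. This is equivalent to
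$$XV_j\subset V_{\varphi(j)}\qquad(1\le j\le N-k).\tag{4}$$
Indeed, suppose $j>N-k$. If $i\le k$, there is no condition on $X_{ij}$. If $i>k$, the condition follows from (4) and the symmetry $X_{ij}=\pm X_{N+1-j,N+1-i}$.

Let $P$ be the stabilizer of $V_1\subset\dots\subset V_m$. Since $\varphi$ is constant for $m<j\le N-m$, condition (4) depends only on this partial flag and its perpendicular. Thus $I$ is $P$-stable. As $\lambda$ is a character of $P$, it suffices to prove vanishing on
$$Y=G\times^PI.$$

### 3.2. The Bott–Samelson variety

Let $R=\mathbb C[[t]]$ and $L_0=V\otimes R$. A *chain* is an increasing sequence $(\Lambda_d)_{d\in\mathbb Z}$ of $R$-lattices in $V((t))$ such that $\Lambda_d$ has relative dimension $d$ over $L_0$ and $\Lambda_{d-N}=t\Lambda_d$. Varying only the lattices with $d\equiv r \pmod N$ gives a projective line of chains, which we call an *$r$-line*.

For a word $r_1,\dots,r_\ell$ in $\mathbb Z/N$, let $Z$ be the variety of sequences of chains $(\Lambda^0,\dots,\Lambda^\ell)$ such that $\Lambda^0_0=L_0$ and $\Lambda^{a-1},\Lambda^a$ lie on a common $r_a$-line. It is a tower of $\mathbb P^1$-bundles over the flag variety $Z_0$ of $GL(V)$, which parametrizes $\Lambda^0$. The divisors
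$$D_a=\{\Lambda^a=\Lambda^{a-1}\}$$
come from sections of these bundles and have simple normal crossings.

Let $\omega_d^{(a)}$ be the dual relative determinant of $\Lambda^a_d$ over $L_0$. It is a Plücker class, hence nef, and it depends only on $d$ modulo $N$. For $\mu\in\mathbb Q^{\mathbb Z/N}$, put
$$e_d^{(a)}=\omega_d^{(a)}-\omega_{d-1}^{(a)},\qquad \mu^{(a)}=\sum_{d\in\mathbb Z/N}\mu_de_d^{(a)},\qquad \rho^{(a)}=\sum_{d\in\mathbb Z/N}\omega_d^{(a)}.$$
Call $\mu$ *small* if $\max\mu_d-\min\mu_d<1$.

For $r=r_a$, the divisor $D_a$ is the zero locus of the map $\Lambda_r^a/\Lambda^a_{r-1}\to\Lambda^a_{r+1}/\Lambda_r^{a-1}$. Therefore
$$e_r^{(a)}=e_{r+1}^{(a-1)}+D_a,\qquad e_{r+1}^{(a)}=e_r^{(a-1)}-D_a.$$
Writing $s_r$ for the transposition of $r$ and $r+1$, we get
$$\mu^{(a)}=(s_r\mu)^{(a-1)}+(\mu_r-\mu_{r+1})D_a.\tag{5}$$

The relative tangent class of step $a$ is $e_r^{(a)}-e_{r+1}^{(a)}=D_a+\rho^{(a)}-\rho^{(a-1)}$, and $-K_{Z_0}=2\rho^{(0)}$. This gives the standard formula
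$$-K_Z=\sum_aD_a+\rho^{(0)}+\rho^{(\ell)}.\tag{6}$$

### 3.3. The word

We build the word in stages. Each stage is a reduced word for the longest element on a proper interval of $\mathbb Z/N$. It allows an arbitrary new choice of the lattices indexed by that interval.

For $j=1,\dots,N-k$, stage $j$ uses the interval
$$j,\ j+1,\ \dots,\ N+\varphi(j)-1.$$
It fixes the lattices with indices $\varphi(j),\dots,j-1$. Let $L_j$ be the lattice of index $j$ at the end of stage $j$. By induction, the chain at that time contains $L_{\varphi(j)},\dots,L_j$. Hence
$$L_0\subset L_1\subset\dots\subset L_{N-k},\qquad tL_j\subset L_{\varphi(j)}.\tag{7}$$
Conversely, every sequence (7) with one-dimensional steps occurs, since $L_{\varphi(j)}\subset\dots\subset L_j$ extends to a chain.

A last stage uses the interval $N-k+1,\dots,N+k-1$. The final chain $\Lambda=\Lambda^\ell$ is then an arbitrary chain with
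$$\Lambda_j=L_j\qquad(k\le j\le N-k).$$
From now on, classes without a superscript refer to $\Lambda$.

## 4. A bundle of Hermitian forms

### 4.1. Construction

Define integers $c,p,\sigma$ by the following table.

| | $c$ | $p$ | $\sigma$ |
|---|---|---|---|
| orthogonal | $m$ | $N-2m$ | $0$ |
| symplectic | $N-k$ | $2k$ | $n$ |

Let $\Sigma$ be the set of integers not congruent modulo $N$ to any of $c+1,\dots,c+p-1$. It contains $k,\dots,m$ and is stable under $d\mapsto N-d$.

Let a bar denote $t\mapsto-t$. For a matrix $H$, put $H^\dagger=\overline H^{\,*}$, where $*$ is the adjoint for $\langle\,,\rangle$. A matrix with $H^\dagger=-H$ defines forms on $V((t))$ by
$$h(u,v)=\langle Hu,\bar v\rangle,\qquad \beta(u,v)=\operatorname{Res}_{t=0}h(u,v).$$
They satisfy $\beta(v,u)=\tau\beta(u,v)$ and $\beta(tu,v)=-\beta(u,tv)$.

Let $\mathcal H$ be the space of such matrices over $R/t^\nu$, where $\nu$ is large. Define $\mathcal E\subset Z\times\mathcal H$ by
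$$h(\Lambda_d,\Lambda_{N-d})\subset R\qquad(d\in\Sigma).\tag{8}$$
Equivalently, $\beta(\Lambda_d,\Lambda_{N-d})=0$ for $d\in\Sigma$. Any matrix over $\mathbb C((t))$ satisfying (8) is automatically integral, because $L_0\subset\Lambda_k\subset\Lambda_{N-k}$.

Locally on $Z$, choose vectors $u_d$ spanning $\Lambda_d/\Lambda_{d-1}$, with $u_{d-N}=tu_d$. The functions $\beta_{ij}=\beta(u_i,u_j)$ are coordinates on the space of forms, subject only to
$$\beta_{ij}=\tau\beta_{ji},\qquad\beta_{i-N,j}=-\beta_{i,j-N}.\tag{9}$$
Condition (8) sets some of these coordinates to zero. So $\mathcal E$ is a vector subbundle of $Z\times\mathcal H$. Let $\mathcal Q$ be the quotient bundle.

A form in $\mathcal E$ induces a symmetric form on the $p$-dimensional space $\Lambda_{c+p}/\Lambda_c$. It is $\beta(u,v)$ in the orthogonal case and $\beta(u,tv)$ in the symplectic case. By (9), every symmetric form arises.

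Let $\Gamma\subset\mathcal E$ be the divisor of the product of the determinants of this form on $\Lambda_{c+s}/\Lambda_c$, for $1\le s<p$. Then
$$\Gamma\sim2\gamma,\qquad\text{where }\gamma=\sum_{s=1}^{p-1}(\omega_{c+s}-\omega_c).$$

**Lemma 1.** $\det\mathcal Q\equiv\rho+\omega_c-\omega_\sigma-\gamma$.

*Proof.* Put $o=c+\lfloor p/2\rfloor$. First impose (8) for all integers $d$, and call the resulting quotient bundle $\mathcal Q'$. Its equations are $\beta_{ij}=0$ for $i+j\le N$. We claim that
$$\det\mathcal Q'\equiv\rho+\omega_o-\omega_\sigma.\tag{10}$$

The sections of the tower show that the curve classes of $Z$ are spanned by curves along which $\Lambda$ traverses an $r$-line. On such a curve, $\omega_r$ has degree one and the other $\omega_d$ have degree zero.

The degree of $\det\mathcal Q'$ is the sum of the degrees of $e_i+e_j$ over the independent equations $\beta_{ij}$. To compute it, we may enlarge $\mathcal H$ to a finite-dimensional space of forms stable under the $SL_2$ of the line. Extend $s_r$ periodically to $\mathbb Z$. Equations exchanged or fixed by $s_r$ contribute zero in total. Only those with
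$$i+j\le N<s_r(i)+s_r(j)$$
remain. Up to the identifications (9), they are as follows.

* If $r\not\equiv o,\sigma$, there is one, namely $\beta_{r,N-r}$. It has degree $1$.
* If $r\equiv o$, there is one, of degree $2$. It is $\beta_{nn}$ in the orthogonal case, for either parity of $N$, and $\beta_{0N}$ in the symplectic case.
* If $r\equiv\sigma$, the only candidate is $\beta_{\sigma,N-\sigma}$, which vanishes identically by (9).

This proves (10).

Passing from $\mathcal Q'$ to $\mathcal Q$ drops the entries with $i\le j$ and $i+j\le p$ of the symmetric $p\times p$ matrix. Their total class is
$$\sum_{1\le i\le j,\ i+j\le p}(e_{c+i}+e_{c+j})=\gamma+\omega_o-\omega_c.$$
Subtracting this from (10) proves the lemma. ∎

### 4.2. The slice

Embed $\mathfrak g$ in $\mathcal H$ by $X\mapsto t-X$. Put
$$\mathcal Z=\mathcal E\times_{\mathcal H}\mathfrak g\subset Z\times\mathfrak g,\qquad \mathcal Z_J=\mathcal Z\cap\bigcap_{a\in J}D_a\quad(J\subset\{1,\dots,\ell\}).$$

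**Lemma 2.** *Each $\mathcal Z_J$ is smooth. If $0\le\kappa_a<1$ and $0\le\theta<\frac12$, the pair $\big(\mathcal Z_J,\sum_{a\notin J}\kappa_aD_a+\theta\Gamma\big)$ is klt. Moreover,*
$$-K_{\mathcal Z}\equiv\sum_aD_a+\rho^{(0)}+\omega_\sigma-\omega_c+\gamma.\tag{11}$$

*Proof.* We first treat the corresponding strata of $\mathcal E$. Locally, each is the product of a stratum of $Z$, the space of symmetric $p\times p$ matrices, and an affine space. It suffices to show that the product of the leading principal minors of a symmetric matrix has log canonical threshold at least $\frac12$.

Give the entry $z_{ij}$ the weight $(i+j)^2$. By strict convexity, the unique term of least weight in the $s$-th minor is $\pm\prod_i z_{i,s+1-i}$. These monomials use disjoint variables for different $s$. So the product of the minors degenerates, under a one-parameter torus, to a monomial with exponents at most $2$. Semicontinuity of the threshold gives the bound at the origin, and homogeneity gives it everywhere.

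Next we transfer these properties to $\mathcal Z$. The group $\mathcal G=GL_N(R/t^\nu)$ acts on $Z$, $\mathcal H$ and $\mathcal E$, preserving $\Gamma$ and every $D_a$. We claim that the map
$$\mathcal G\times\mathfrak g\to\mathcal H,\qquad (g,X)\mapsto g^\dagger(t-X)g$$
is smooth. Represent $H\in\mathcal H$ by a polynomial with $H^\dagger=-H$. Divide it as $H=(t-X)A+C$ with $C$ constant. Then
$$2H=H-H^\dagger=(t-X)A+A^\dagger(t-X)+(C-C^*),$$
and $C-C^*\in\mathfrak g$. So the differential is onto at every $(1,X)$, and by equivariance everywhere.

By base change, the action map $\mathcal G\times\mathcal Z\to\mathcal E$ is smooth. The smoothness, normal crossing and klt properties therefore pass to $\mathcal Z$ and its strata.

Finally, $\mathcal Z$ is the transverse zero locus of a section of $\mathcal Q$ on $Z\times\mathfrak g$. Adjunction, (6) and Lemma 1 give (11). ∎

**Lemma 3.** *After possibly discarding some connected components of $\mathcal Z$, there is a projective surjection $q:\mathcal Z\to Y$ over $\mathfrak g$ such that*
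$$q^*\mathcal L_{\varepsilon_1+\dots+\varepsilon_j}=\omega_j\equiv\omega_{N-j}\qquad(k\le j\le m).$$

*Proof.* Take a point of $\mathcal Z$ lying over $X$, and write $\Lambda^\vee$ for the $h$-dual of a lattice $\Lambda$.

The determinant of the pairing $h:\Lambda_d\times\Lambda_{N-d}\to\mathbb C((t))$ has valuation $\operatorname{val}\det(t-X)-N$. By (8), this is nonnegative. Hence $X$ is nilpotent, the valuation is zero, and
$$\Lambda_d^\vee=\Lambda_{N-d}\qquad(d\in\Sigma).$$

The map $v\mapsto(t-X)^{-1}v$ identifies $V$ with $L_0^\vee/L_0$. It takes $X$ to multiplication by $t$, and $\langle\,,\rangle$ to $-\beta$. Since $L_{N-k}=L_k^\vee\subset L_0^\vee$, each $L_j$ defines a subspace $V_j=L_j/L_0$ of $V$.

For $k\le j\le m$ we have $V_{N-j}=V_j^\perp$, so $V_m$ is isotropic. Condition (7) becomes (4). Thus $(V_1\subset\dots\subset V_m,X)$ is a point of $Y$. In type D with $m=n$, we keep only the components of $\mathcal Z$ on which $V_n$ lies in the standard family of Lagrangians. This defines $q$, and the formula for the line bundles follows.

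Conversely, take a point of $Y$ and refine its flag to a complete self-perpendicular flag. The preimages of these subspaces in $L_0^\vee$ satisfy (7), so they are realized by the first $N-k$ stages. It remains to complete $L_k\subset\dots\subset L_{N-k}$ to a chain satisfying (8).

In the symplectic case any completion works. In the orthogonal case, choose a self-perpendicular complete flag in $t^{-1}L_k/L_{N-k}$ for the nondegenerate alternating form $\beta(u,tv)$. The last stage realizes this choice, so $q$ is onto. ∎

## 5. Vanishing

Moving a weight from $\Lambda^\ell$ to $\Lambda^0$ by (5) changes the coefficients of the $D_a$ in (11), and some may exceed one. The next lemma handles these by passing to strata.

**Lemma 4.** *Let $0\le a\le\ell$, let $J\subset\{a+1,\dots,\ell\}$, and put $S=\mathcal Z_J$. Suppose that a line bundle $M$ on $S$ satisfies*
$$M-K_S\equiv\sum_{b\le a}D_b+\sum_{b>a,\ b\notin J}\kappa_bD_b+\theta\Gamma+\rho^{(0)}+\mu^{(a)}+\Pi,\tag{12}$$
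*with rational coefficients, where $0<\kappa_b\le1$, $0\le\theta<\frac12$, $\mu$ is small, and $\Pi$ is nef. Then $H^{>0}(S,M)=0$.*

*Proof.* We use induction on $a$.

Suppose $a=0$. Since $\mu$ is small, the class
$$\rho^{(0)}+\mu^{(0)}=\sum_{d=1}^{N-1}(1+\mu_d-\mu_{d+1})\,\omega_d^{(0)}$$
is ample on $Z_0$. The stratum $Z_J=\bigcap_{b\in J}D_b$ of $Z$ is a tower of $\mathbb P^1$-bundles over $Z_0$, with sections $D_b$ for $b\notin J$. Hence some divisor $A=\sum_{b\notin J}n_bD_b$, with all $n_b>0$, is ample relative to $Z_0$.

For small rational $\delta>0$, the class $\delta A+\rho^{(0)}+\mu^{(0)}$ is therefore ample on $Z_J$. It is then relatively ample on $S\subset Z_J\times\mathfrak g$. By Lemma 2, the boundary
$$\Theta=\sum_{b\notin J}(\kappa_b-\delta n_b)D_b+\theta\Gamma$$
is klt. Kawamata–Viehweg gives the vanishing.

Now suppose $a>0$. Put $r=r_a$ and $d=\mu_r-\mu_{r+1}$, so that $-1<d<1$. By (5),
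$$D_a+\mu^{(a)}=(1+d)D_a+(s_r\mu)^{(a-1)},$$
and $s_r\mu$ is small. If $d\le0$, the induction hypothesis applies with $\kappa_a=1+d$.

If $d>0$, use the exact sequence
$$0\to M(-D_a)\to M\to M|_{S\cap D_a}\to0.$$
The first term satisfies (12) for $a-1$, with $\kappa_a=d$ and weight $s_r\mu$.

For the last term, adjunction removes the summand $D_a$ from (12). On $D_a$ we also have $\mu^{(a)}=\mu^{(a-1)}$. So the last term satisfies (12) for $a-1$, with index set $J\cup\{a\}$ and weight $\mu$.

Neither term has higher cohomology, so $M$ has none. ∎

**Proof of Theorem B.** We first claim that
$$q^*\mathcal L_\lambda+\omega_\sigma-\omega_c\equiv\Pi+\mu^{(\ell)}\tag{13}$$
with $\Pi$ nef and $\mu$ small.

In the symplectic case, Lemma 3 identifies the left side numerically with the class of the weight $\lambda+\varepsilon_{k+1}+\dots+\varepsilon_n$. This class is nef by (3S), and we take $\mu=0$.

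In the orthogonal case, the left side equals
$$\big(q^*\mathcal L_\lambda-\tfrac12\omega_m\big)+\tfrac12\omega_0-\tfrac12(e_1+\dots+e_m).$$
The first summand is nef by (3O), the second is nef, and the last comes from a small $\mu$. This proves (13).

Next write $\gamma\equiv\theta\Gamma+(1-2\theta)\gamma$. The class $\gamma$ is a linear combination of the $e_d$. If $\theta<\frac12$ is close enough to $\frac12$, adding $(1-2\theta)\gamma$ to $\mu$ leaves it small. By (11) and (13), the bundle $q^*\mathcal L_\lambda$ then satisfies (12) with $a=\ell$ and $J=\varnothing$. Lemma 4 gives
$$H^{>0}(\mathcal Z,q^*\mathcal L_\lambda)=0.\tag{14}$$

It remains to descend to $Y$. The weight $\eta=\sum_{j\le m}(\varepsilon_1+\dots+\varepsilon_j)$ is ample on $G/P$, and its positive multiples satisfy (3O) or (3S), respectively. For $j\gg0$, Serre's theorems show that the sheaves $R^iq_*\mathcal O_{\mathcal Z}\otimes\mathcal L_{j\eta}$ are globally generated and have no higher cohomology. The Leray spectral sequence and (14) then force $R^iq_*\mathcal O_{\mathcal Z}=0$ for $i>0$.

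Applying (14) to $\lambda$ now gives
$$H^{>0}(Y,q_*\mathcal O_{\mathcal Z}\otimes\mathcal L_\lambda)=0.$$
Since $Y$ is normal and $q$ is onto, $\mathcal O_Y$ is a direct summand of $q_*\mathcal O_{\mathcal Z}$. The splitting is the normalized trace on a dominating component of the Stein factorization. Hence $H^{>0}(Y,\mathcal L_\lambda)=0$. ∎
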